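# The homological conjectures in mixed characteristic by a Witt vector computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schoutens proved five homological conjectures for local algebras essentially of finite type over a mixed characteristic discrete valuation ring, provided the residue characteristic is large compared with the complexity of the data. We give a short proof of all five, with no restriction on the prime or on the complexity. It uses only classical commutative algebra and the coordinate formulas for Witt vectors. The key observation is that the Witt vector equation $f=([t]-p)z$ becomes a triangular system of monic equations modulo $t$.

## 1. Introduction

Fix a prime $p$. Throughout, a *local ring* is a Noetherian local ring of residue characteristic $p$.

**Main Theorem.** *Let $(C,\mathfrak m)$ be a local ring of dimension $d$.*

1. **Improved new intersection.** *Let $F_\bullet$ be a complex $0\to F_s\xrightarrow{\varphi_s}\cdots\xrightarrow{\varphi_1}F_0\to0$ of finite free $C$-modules. Put $r_i=\sum_{j=i}^s(-1)^{j-i}\operatorname{rank}F_j$, and let $I_i$ be the ideal of $r_i\times r_i$ minors of $\varphi_i$. Suppose that $\dim C/I_i\le d-i$ for $1\le i\le s$, and that some $\tau\in H_0(F_\bullet)\setminus\mathfrak mH_0(F_\bullet)$ generates a module of finite length. Then $d\le s$.*

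2. **Monomials.** *Let $y_1,\dots,y_d$ be a system of parameters. If $J\subset\mathbb Z[Y_1,\dots,Y_d]$ is a monomial ideal and $Y^\nu\notin J$, then $y^\nu\notin J(y)C$.*

3. **Direct summands.** *If $C$ is regular, every module-finite ring extension $C\subset D$ splits as a map of $C$-modules.*

4. **Vanishing of maps of Tor.** *Let $C\to D\to E$ be ring maps whose composite is a local map of regular local rings. Suppose that $D$ is a domain and that $C\to D$ is integral and injective. Then $\operatorname{Tor}_i^C(M,D)\to\operatorname{Tor}_i^C(M,E)$ is zero for every $C$-module $M$ and every $i\ge1$.*

5. **Hochster–Roberts.** *Let $C\to D$ be a local map to a regular local ring. Suppose it is cyclically pure, that is, $ID\cap C=I$ for every ideal $I$ of $C$. Then $C$ is Cohen–Macaulay.*

### Previous results

The main results of Schoutens [S1, §§8–11] are these five statements for local algebras essentially of finite type over a mixed characteristic discrete valuation ring. They assume that $p$ exceeds a bound depending on the number of variables, the degrees of the defining data and, in some cases, further invariants. The Main Theorem contains each of them with that assumption removed.

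Schoutens's proof uses the Ax–Kochen–Ershov principle, a dimension theory for algebras over ultraproducts, and the Hochster–Huneke theorem on absolute integral closures. He gave further asymptotic results in [S2, §13].

The unrestricted statements are also known. André [A1] proved the direct summand conjecture and the existence of big Cohen–Macaulay algebras, which give (1)–(3). Bhatt [Bh] shortened the proof of (3). Heitmann and Ma [HM] proved (4) for $E$ of mixed characteristic, and deduced that direct summands of regular rings are Cohen–Macaulay. André's weak functoriality theorem [A2] gives (4) and (5) in general; see also Gabber [Ga].

The shortest construction of big Cohen–Macaulay algebras that I know is in Ma's note [Ma]. It takes as input the theory of perfectoid rings and André's flatness lemma, which is proved using perfectoid or prismatic theory [A1, BS, ČS]. Tang's short proof [Ta] of the derived direct summand theorem rests on the theory of [BS].

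### What is new

The contribution is the proof. Lemmas 1 and 2 below, about a page of computation, replace the flatness lemma and all the theory behind it. Applying the same computation to a discrete valuation ring shows that the resulting algebras are nontrivial. We use no perfectoid or prismatic theory, almost mathematics, absolute integral closures, algebra modifications or model theory. We do not assume the homological conjectures in equal characteristic.

Experts will recognize the ring $W(\Lambda)$ of Lemma 2 as a coordinate version of a perfected prismatic envelope. Regularity properties of such objects are known through prismatic theory [BS, B+]. The element $[t]-p$ goes back to Fontaine, and the Witt vector viewpoint on prisms is due to Drinfeld and Bhatt–Lurie [BL]. I have not found the direct argument given here in the literature.

The surrounding ideas are borrowed, and are proved here in the form needed:

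* viewing a domain as a component of a complete intersection, as in [Ma];
* localizing a countable product, due to Gabber [Ga];
* treating (4) by splittings, Rees algebras and height one primes, following Ranganathan [Ra] and [HM];
* the classical applications of big Cohen–Macaulay algebras [Ho, HH, BH].

## 2. Standard facts

A sequence is *weakly regular* on a module if each term is a nonzerodivisor modulo the preceding terms. It is *regular* if the final quotient is also nonzero. An algebra over a local ring is *big Cohen–Macaulay* if every system of parameters is regular on it.

We freely use textbook material from [Mat], including Cohen's structure theorems and the finiteness of the normalization of a complete local domain. We also use the following facts.

* **(F1)** Every local ring $(C,\mathfrak m)$ has a flat local extension that is complete, has algebraically closed residue field, and has maximal ideal generated by $\mathfrak m$ [EGA, $0_{\rm III}$.10.3.1].
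* **(F2)** If one system of parameters of $C$ is regular on a module, then every system of parameters is regular on its $\mathfrak m$-adic completion [BH, 8.5.3].
* **(F3)** Let $F_\bullet$ be a finite free complex with ideals of minors $I_i$ as in (1), and let $M$ be any module. If each $I_i$ is the unit ideal or contains an $M$-regular sequence of length $i$, then $F_\bullet\otimes M$ is acyclic [BH, 9.1.6].
* **(F4)** An injection of modules with finitely presented cokernel splits if it stays injective after tensoring with every module [Mat, 7.14].
* **(F5)** A local map $C\to E$ with $E$ complete factors as $C\to C'\to E$, where $C'$ is a complete local ring, $C\to C'$ is flat and local with regular closed fibre, and $C'\to E$ is surjective [AFH, 1.1].

**Perfection.** For an $\mathbb F_p$-algebra $L$, let $L_{\rm perf}$ be the direct limit of $L\to L\to\cdots$ along Frobenius. A regular sequence on $L$ remains regular on $L_{\rm perf}$. Indeed, it acts on the $e$-th term through its $p^e$-th powers, which form a regular sequence [Mat, 16.1]. Weak regularity passes to the limit, and so does the condition that $1$ lies outside the ideal.

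**Witt vectors** (see [Se, II, §6]). For an $\mathbb F_p$-algebra $\Lambda$, write elements of $W(\Lambda)$ as $w=(w_0,w_1,\dots)$, and put $[a]=(a,0,0,\dots)$. The map $w\mapsto w_0$ is a ring map, and $a\mapsto[a]$ is multiplicative. The coordinate $(v\pm w)_i$ equals $v_i\pm w_i$ plus a universal polynomial in the coordinates of index less than $i$. Moreover,

$$[a]w=(aw_0,\ a^pw_1,\ a^{p^2}w_2,\dots),\qquad [a]+pw=(a,\ w_0^p,\ w_1^p,\dots).\tag{W}$$

If $\Lambda$ is perfect, then $W(\Lambda)$ is $p$-torsion-free and $W(\Lambda)/(p)=\Lambda$.

## 3. The computation

**Lemma 1.** *Let $\Lambda$ be a perfect $\mathbb F_p$-algebra, and let $t\in\Lambda$ satisfy $\bigcap_nt^n\Lambda=0$. If $[a]$ is nilpotent in $W(\Lambda)/([t]-p)$, then $a=0$.*

*Proof.* Since $\Lambda$ is reduced, we may replace $a$ by a power and assume that $[a]+pw=[t]w$ for some $w$. Put $v_i=w_i^{1/p^i}$. Comparing coordinates by (W) gives

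$$a=tv_0,\qquad v_0=tv_1,\qquad v_1=tv_2,\qquad\dots$$

Hence $a\in\bigcap_nt^n\Lambda=0$. ∎

Fix an algebraically closed field $k$ of characteristic $p$, and put $\mathcal O=W(k)$. For a finite set $X$ of variables there is an $\mathcal O$-algebra map

$$\iota:\mathcal O[[X]]\to W(k[[X]]),\qquad x\mapsto[x]\quad(x\in X).$$

It is the inverse limit of the maps $\mathcal O[X]/(X)^n\to W(k[X]/(X)^n)$, and it is compatible with enlarging $X$. The coordinate $\iota(f)_0$ is the reduction $\bar f$ of $f$ modulo $p$.

Call a complete local $\mathcal O$-algebra $A$ with residue field $k$ *admissible* if it is a complete intersection and is either $p$-torsion-free or killed by $p$. In the first case, a system of parameters is *adapted* if it begins with $p$. In the second case, every system of parameters is adapted.

**Lemma 2.** *To each $\mathcal O$-algebra surjection $\mathcal O[[X]]\to A$ with $A$ admissible, one can attach a perfect $k[[X]][t]$-algebra $\Lambda$ with $\bigcap_nt^n\Lambda=0$, such that the ring*

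$$B=W(\Lambda)/([t]-p)$$

*has the following properties.*

* **(a)** *The map $\mathcal O[[X]]\to B$ induced by $\iota$ factors through $A$.*
* **(b)** *Every adapted system of parameters of $A$ is regular on $B$.*
* **(c)** *Let $\mathcal O[[X']]\to A'$ be another such surjection, with $X\subset X'$, and let $A\to A'$ be compatible with the two surjections. Then there is an $A$-algebra map $B\to B'$ induced by a $k[[X]][t]$-algebra map $\Lambda\to\Lambda'$.*

*Proof.* If $pA=0$, take $\Lambda=A_{\rm perf}$ with $t$ acting as $0$. Then $B=A_{\rm perf}$, and (a) and (b) hold. So does (c), since $pA'=0$ as well.

Now let $A$ be $p$-torsion-free. The kernel of $\mathcal O[[X]]\to A$ is generated by a regular sequence $f_1,\dots,f_c$. Permuting the regular sequence $f_1,\dots,f_c,p$ shows that $\bar f_1,\dots,\bar f_c$ is regular in $k[[X]]$, with quotient $A/pA$.

*Step 1: divide each $\iota(f_j)$ by $[t]-p$.* Introduce Witt vectors $z_j=(z_{j,0},z_{j,1},\dots)$ with indeterminate coordinates, for $1\le j\le c$. Let

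$$\varepsilon_{j,i}\in k[[X]][t,z_{j,0},\dots,z_{j,i}]$$

be the $i$-th coordinate of $\iota(f_j)+pz_j-[t]z_j$. Put

$$L_n=k[[X]][t,\ z_{j,i}:i\le n]\big/(\varepsilon_{j,i}:i\le n),\qquad L=\varinjlim L_n.$$

Modulo $t$, the vector $[t]z_j$ vanishes, while $pz_j=(0,z_{j,0}^p,z_{j,1}^p,\dots)$. Therefore, modulo $t$,

$$\varepsilon_{j,0}\equiv\bar f_j,\qquad \varepsilon_{j,i}\equiv z_{j,i-1}^p+\big(\text{an element of }k[[X]][z_{j,0},\dots,z_{j,i-2}]\big)\quad(i\ge1).\tag{$*$}$$

Order the equations by increasing $i$. After the $\bar f_j$, each equation in $(*)$ is monic in a variable that does not occur in the preceding ones. This has two consequences.

First, $L/tL$ is a nonzero free $A/pA$-module. A basis consists of the monomials in the $z_{j,i}$ with all exponents less than $p$.

Second, the sequence consisting of $t$ followed by the $\varepsilon_{j,i}$ with $i\le n$ is weakly regular in the Noetherian ring $k[[X]][t,z_{j,i}:i\le n]$. After localizing at any prime containing this sequence, we may move $t$ to the end. Thus $t$ is a nonzerodivisor on $L_n$ locally at every prime containing $t$, and hence on $L_n$. It is therefore a nonzerodivisor on $L$.

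Let $p,y_2,\dots,y_d$ be a system of parameters of $A$, and choose $\bar y_i\in k[[X]]$ representing $y_i$ in $A/pA$. We have shown that $t,\bar y_2,\dots,\bar y_d$ is regular on $L$, because $A/pA$ is Cohen–Macaulay. Hence it is regular on $L_{\rm perf}$.

*Step 2: separate.* Put $N=\bigcap_nt^nL_{\rm perf}$ and $\Lambda=L_{\rm perf}/N$. If $a^p\in t^{pn}L_{\rm perf}$, then $a\in t^nL_{\rm perf}$. So $N$ is radical and $\Lambda$ is perfect. Clearly $\bigcap_nt^n\Lambda=0$.

Cancelling $t$ shows that $ta\in N$ implies $a\in N$. Also $\Lambda/t\Lambda=L_{\rm perf}/tL_{\rm perf}$. Thus $t,\bar y_2,\dots,\bar y_d$ is regular on $\Lambda$.

*Step 3: check (a)–(c).* By construction, $\iota(f_j)=([t]-p)z_j$ in $W(\Lambda)$. This gives (a).

Suppose that $pb=([t]-p)w$ in $W(\Lambda)$. Then $tw_0=0$, so $w_0=0$ and $w=pw'$ for some $w'$. Cancelling $p$ gives $b=([t]-p)w'$. Hence $p$ is a nonzerodivisor on $B$. Since $B/pB=\Lambda/t\Lambda$, Step 2 gives (b).

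In the situation of (c), each $f_j$ vanishes in $A'$ and hence in $B'$. So $\iota(f_j)=([t]-p)w_j$ for some $w_j\in W(\Lambda')$. Sending the coordinates of $z_j$ to those of $w_j$ defines a $k[[X]][t]$-algebra map $L\to\Lambda'$. It extends to $L_{\rm perf}$ because $\Lambda'$ is perfect. It kills $N$ because $\bigcap_nt^n\Lambda'=0$. ∎

## 4. Big Cohen–Macaulay algebras

The next lemma lets us pass from a complete intersection to one of its components.

**Lemma 3.** *Let $A_1\to A_2\to A_3$ be local $\mathcal O$-algebra maps of admissible rings, with $A_3$ a discrete valuation ring. Let $g$ be an element of the maximal ideal of $A_1$ with nonzero image in $A_3$. Put*

$$J_i=\{h\in A_i: gh\text{ is nilpotent}\}.$$

*Then there are $A_i/J_i$-algebras $T_i$, with compatible maps $T_1\to T_2\to T_3$, such that every adapted system of parameters of $A_i$ is regular on $T_i$.*

*Proof.* Each $J_i$ is a proper ideal. Choose finite sets $X_1\subset X_2\subset X_3$ and compatible surjections $\mathcal O[[X_i]]\to A_i$ such that a variable $x\in X_1$ maps to $g$, and each $J_i$ is generated by images of variables in $X_i$. This is arranged by adding enough variables at each stage. Lemma 2 gives $\Lambda_1\to\Lambda_2\to\Lambda_3$ and $B_1\to B_2\to B_3$.

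Put $g_e=[x^{1/p^e}]\in B_1$, so that $g_e^{p^e}=g$. If $x'\in X_i$ maps into $J_i$, then $[xx']$ is nilpotent in $B_i$. Lemma 1 gives $xx'=0$ in $\Lambda_i$. Since $\Lambda_i$ is reduced, $x^{1/p^e}x'=0$. Thus

$$g_eJ_iB_i=0\qquad\text{for all }e\ge0.$$

Define

$$T_i=\Big(\prod_{e\ge0}B_i\Big)[\gamma^{-1}],\qquad\gamma=(g_0,g_1,g_2,\dots),$$

with $A_i$ acting diagonally. Then $J_iT_i=0$. Products and localization preserve weak regularity of a finite sequence, so adapted systems of parameters of $A_i$ are weakly regular on $T_i$.

It remains to show that these systems generate proper ideals. Every $T_i$ maps to $T_3$, so it suffices to prove $\pi T_3\ne T_3$ for a uniformizer $\pi$ of $A_3$.

Suppose otherwise. Then there is an $n$ such that $g_e^n\in\pi B_3$ for all $e$. Taking $p^e$-th powers gives $g^n\in\pi^{p^e}B_3$ for all $e$. In $A_3$, the element $g^n$ is a unit times a fixed power of $\pi$. But Lemma 2(b) implies that $\pi$ is a nonzerodivisor and a nonunit in $B_3$. This is a contradiction for large $e$. ∎

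**Theorem 4.** *Let $R$ be a complete local domain with algebraically closed residue field $k$, and let $Q$ be a prime such that $R_Q$ is regular. Then there is an $R$-algebra map $\mathcal B\to\mathcal B'$, where $\mathcal B$ is a big Cohen–Macaulay $R$-algebra and $\mathcal B'$ is a big Cohen–Macaulay $R/Q$-algebra.*

*Proof.* If $Q$ is maximal, then $R$ is regular and we take $R\to k$. Assume that $Q$ is not maximal.

Write $R=S/P$ and $R/Q=S/P'$. Here $S$ is a power series ring over $k$ if $pR=0$, and over $\mathcal O$ otherwise. We construct the data for Lemma 3.

*The ring $A_1$.* Put $c=\operatorname{ht}P$. Since $S_{P'}$ and $R_Q$ are regular, the vector space $PS_{P'}/P'PS_{P'}$ has dimension $c$. Choose $f_1,\dots,f_c\in P$ successively so that:

* their images in this vector space are linearly independent;
* $f_i$ lies in no associated prime of $(p,f_1,\dots,f_{i-1})$.

Prime avoidance, which allows one of the avoided ideals to be non-prime, makes this possible provided that none of these associated primes contains $P$. If $p=0$ in $S$, they have height $i-1<c$. Otherwise they have height $i\le c$ and contain $p\notin P$. In neither case can they contain $P$.

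Put $I=(f_1,\dots,f_c)$. Then $A_1=S/I$ is admissible, $\dim A_1=\dim R$, and $IS_{P'}=PS_{P'}$.

*The ring $A_2$.* Enlarge $I$ to an ideal $I'\subset P'$ of the same height as $P'$, with $A_2=S/I'$ admissible. If $p\in P'$, do this by extending, inside $P'$, a regular sequence that generates $I+pS$. If $p\notin P'$, adjoin to $I$ elements of $P'$ that continue the regular sequence $p,f_1,\dots,f_c$; these exist by the same height count. In both cases $\dim A_2=\dim R/Q$.

*The element $g$.* We have $IS_{P'}=PS_{P'}$, and $P'$ is minimal over $I'$. So there is $g\in S\setminus P'$ with

$$gP\subset I,\qquad gP'\subset\sqrt{I'}.$$

Since $P'$ is not maximal, we may take $g$ in the maximal ideal of $S$.

*The ring $A_3$.* Extend $g$ to a system of parameters of $R/Q$. Divide $R/Q$ by a minimal prime over the ideal of the remaining parameters. The result is a one-dimensional complete local domain in which $g\ne0$. Its normalization $A_3$ is a complete discrete valuation ring with residue field $k$, and is therefore admissible.

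Apply Lemma 3. By the choice of $g$, the ring $T_1$ is an $R$-algebra and $T_2$ is an $R/Q$-algebra. The dimension equalities show that systems of parameters of $A_1$ and $A_2$ map to systems of parameters of $R$ and $R/Q$, respectively. By (F2), completing $T_1\to T_2$ at the maximal ideal of $R$ gives the required map. ∎

**Corollary 5.** *Every local ring $C$ has a big Cohen–Macaulay algebra. If $C$ is regular, every such algebra is faithfully flat over $C$.*

*Proof.* Take the extension in (F1) and divide it by a minimal prime of maximal dimension. Systems of parameters of $C$ remain systems of parameters in the resulting domain. Apply Theorem 4 with $Q=0$.

Now let $C$ be regular and $\mathcal B$ big Cohen–Macaulay. We show that $\operatorname{Tor}_i^C(-,\mathcal B)=0$ for $i\ge1$ by descending induction. This holds for $i>\dim C$.

A prime $\mathfrak q$ of height $h$ contains part of a system of parameters $y_1,\dots,y_h$, and $C/\mathfrak q$ embeds in $C/(y_1,\dots,y_h)$. The latter module has no higher Tor with $\mathcal B$, by the Koszul complex. The vanishing of $\operatorname{Tor}_{i+1}^C(-,\mathcal B)$ therefore gives $\operatorname{Tor}_i^C(C/\mathfrak q,\mathcal B)=0$. Prime filtrations and direct limits complete the induction. Flatness is faithful because $\mathfrak m\mathcal B\ne\mathcal B$. ∎

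## 5. Proofs of (1), (2) and (3)

For (1) and (2), fix a big Cohen–Macaulay $C$-algebra $\mathcal B$.

**Proof of (1).** Suppose that $s<d$, and put $H=H_0(F_\bullet)$. By the dimension hypothesis and prime avoidance, each proper ideal $I_i$ contains $i$ elements of a system of parameters. By (F3), $F_\bullet\otimes\mathcal B$ is a resolution of $H\otimes\mathcal B$ of length $s$.

The local cohomology $H^j_{\mathfrak m}(\mathcal B)$ vanishes for $j<d$. Breaking the resolution into short exact sequences gives $H^0_{\mathfrak m}(H\otimes\mathcal B)=0$.

However, $\tau\otimes1$ is killed by a power of $\mathfrak m$. It is nonzero, because its image in $(H/\mathfrak mH)\otimes_{C/\mathfrak m}(\mathcal B/\mathfrak m\mathcal B)$ is a tensor product of nonzero vectors. This is a contradiction. ∎

**Proof of (2).** For any positive integers $a_1,\dots,a_d$, the element $y_i$ is a nonzerodivisor on $\mathcal B/(y_j^{a_j}:j\ne i)$. Hence multiplication by $y_i$ gives an injection

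$$\mathcal B/(y_1^{a_1},\dots,y_d^{a_d})\longrightarrow\mathcal B/(y_1^{a_1},\dots,y_i^{a_i+1},\dots,y_d^{a_d}).$$

Compose such maps, starting from the nonzero class of $1$ in $\mathcal B/(y_1,\dots,y_d)$. This shows that

$$y^\nu\notin(y_1^{\nu_1+1},\dots,y_d^{\nu_d+1})\mathcal B.$$

Finally, $Y^\nu\notin J$ implies $J\subset(Y_1^{\nu_1+1},\dots,Y_d^{\nu_d+1})$. ∎

**Proof of (3).** Choose a maximal ideal $\mathfrak n$ of $D$ of height $d$, and a big Cohen–Macaulay $D_{\mathfrak n}$-algebra $\mathcal B$. Systems of parameters of $C$ are systems of parameters of $D_{\mathfrak n}$, so $\mathcal B$ is faithfully flat over $C$ by Corollary 5.

Thus $M\to M\otimes_C\mathcal B$ is injective for every $C$-module $M$. This map factors through $M\otimes_CD$, so $C\to D$ splits by (F4). ∎

## 6. Proofs of (4) and (5)

Both follow from a lifting statement.

**Proposition 6.** *Let $C$ and $E=C/P$ be regular local rings, and let $D$ be a module-finite torsion-free $C$-algebra. Every $C$-algebra map $\psi:D\to E$ lifts to a $C$-linear map $D\to C$.*

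*Proof.* The obstruction lies in $\operatorname{Ext}_C^1(D,P)$, so its vanishing can be checked after the faithfully flat extension (F1). Both rings remain regular. The algebra $D$ remains torsion-free, since it embeds in a free module. We may therefore assume that $C$ is complete with algebraically closed residue field.

A minimal prime of $D$ contained in $\ker\psi$ meets $C$ in zero. Dividing by it, we may also assume that $D$ is a domain containing $C$. The case $P=0$ is trivial.

*Case 1: $P=uC$ with $u\ne0$.* Let $R$ be the normalization of $D$. It is a complete local domain, finite over $C$. Choose a prime $Q$ of $R$ over $\ker\psi$. Since $Q$ lies over $uC$, it has height one, and $R_Q$ is a discrete valuation ring.

Take $\mathcal B\to\mathcal B'$ from Theorem 4. The extensions $C\subset R$ and $E\subset R/Q$ are finite. By Corollary 5, $\mathcal B$ is flat over $C$ and $\mathcal B'$ is faithfully flat over $E$.

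The composite $D\xrightarrow{\psi}E\to\mathcal B'$ factors through $\mathcal B$. So, for every $C$-module $M$, the composite

$$\operatorname{Tor}_1^C(M,D)\to\operatorname{Tor}_1^C(M,E)\to\operatorname{Tor}_1^C(M,\mathcal B')=\operatorname{Tor}_1^C(M,E)\otimes_E\mathcal B'$$

is zero. The second arrow is injective, so the first is zero.

Pull back $0\to P\to C\to E\to0$ along $\psi$ to get

$$0\to P\to D\times_EC\to D\to0.$$

Its connecting map $\operatorname{Tor}_1^C(M,D)\to M\otimes_CP$ factors through the arrow just shown to vanish. By (F4), the sequence splits. A section followed by the projection to $C$ is the required lift.

*Case 2: $P$ arbitrary.* Write $P=(a_1,\dots,a_r)$, where the $a_i$ are part of a regular system of parameters. Let $u$ be an indeterminate, and form the extended Rees algebra

$$\widetilde C=C[u,a_1/u,\dots,a_r/u]\subset C[u,u^{-1}].$$

It is graded with $\deg u=-1$, and its degree zero part is $C$. We have

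$$\widetilde C/u\widetilde C=\operatorname{gr}_P C=E[Y_1,\dots,Y_r].$$

Consider the maps from polynomial rings

$$\alpha:C[u,Y]\to\widetilde C,\quad Y_i\mapsto a_i/u;\qquad\qquad\beta:D[u,Y]\to E[Y],\quad u\mapsto0,\quad Y_i\mapsto Y_i,$$

where $\beta$ extends $\psi$. On $C[u,Y]$, the map $\beta$ is $\alpha$ followed by reduction modulo $u$.

Going-down holds for $C[u,Y]\subset D[u,Y]$, since the first ring is normal and the second is a domain finite over it. So $\ker\beta$ contains a prime $\mathfrak a$ lying over $\ker\alpha$. Then $\widetilde D=D[u,Y]/\mathfrak a$ is a finite extension domain of $\widetilde C$, and $\beta$ induces a $\widetilde C$-algebra map

$$\widetilde\psi:\widetilde D\to\widetilde C/u\widetilde C$$

extending $\psi$.

Let $\mathfrak M\subset\widetilde C$ be the preimage of the maximal ideal $(\mathfrak m_E,Y)$ of $E[Y]$. The local ring $\widetilde C_{\mathfrak M}$ is regular, because its quotient by the nonzerodivisor $u$ is regular. By the principal case, $\widetilde\psi$ lifts after localization at $\mathfrak M$. Clearing denominators gives $b\in\widetilde C\setminus\mathfrak M$ and a $\widetilde C$-linear map $\sigma:\widetilde D\to\widetilde C$ lifting $b\widetilde\psi$.

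Let $\sigma_0$ be the composite $D\to\widetilde D\xrightarrow{\sigma}\widetilde C\to C$, where the last map takes the degree zero component. It is $C$-linear and lifts $b_0\psi$, where $b_0$ is the degree zero component of $b$. Since $b\notin\mathfrak M$, the element $b_0$ is a unit of $C$. Thus $b_0^{-1}\sigma_0$ lifts $\psi$. ∎

**Corollary 7.** *Let $C\to E$ be a local map of regular local rings with $E$ complete. Let $D$ be a module-finite torsion-free $C$-algebra. Every $C$-algebra map $D\to E$ factors $C$-linearly through a flat $C$-module.*

*Proof.* Take $C\to C'\to E$ as in (F5). The ring $C'$ is regular, and $D\otimes_CC'$ is finite and torsion-free over it. Proposition 6 lifts $D\otimes_CC'\to E$ to a $C'$-linear map into $C'$. Hence $D\to E$ factors through the flat $C$-module $C'$. ∎

**Proof of (4).** Tor commutes with direct limits, so we may assume that $D$ is finite over $C$. By Corollary 7, the map $D\to\widehat E$ induces zero on $\operatorname{Tor}_i^C(M,-)$ for $i\ge1$. The map

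$$\operatorname{Tor}_i^C(M,E)\to\operatorname{Tor}_i^C(M,\widehat E)=\operatorname{Tor}_i^C(M,E)\otimes_E\widehat E$$

is injective, and the result follows. ∎

**Proof of (5).** For every $\mathfrak m$-primary ideal $I$ of $C$, the map $\widehat C/I\widehat C=C/I\to\widehat D/I\widehat D$ is injective. Every proper ideal of $\widehat C$ is an intersection of such ideals $I\widehat C$. Hence $\widehat C\to\widehat D$ is cyclically pure, and we may assume that $C$ and $D$ are complete.

The map $C\to D$ is injective, so $C$ is a domain. By Cohen's theorem, $C$ is finite over a regular local subring $A$. Let $x_1,\dots,x_d$ be a regular system of parameters of $A$. By Corollary 7, the map $C\to D$ factors $A$-linearly through a flat $A$-module $G$.

Suppose that $a\in C$ and $x_{i+1}a\in(x_1,\dots,x_i)C$. By flatness, the image of $a$ in $G$ lies in $(x_1,\dots,x_i)G$. Therefore

$$a\in(x_1,\dots,x_i)D\cap C=(x_1,\dots,x_i)C.$$

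Thus the system of parameters $x_1,\dots,x_d$ is regular on $C$, and $C$ is Cohen–Macaulay. ∎
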